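\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\loc}{loc}
\DeclarePairedDelimiter\Span{\langle}{\rangle}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
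\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\title[Martingale dimension of Sierpi\'nski carpets]{Brownian motion on every generalized Sierpi\'nski carpet has martingale dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Brownian motion on a generalized Sierpi\'nski carpet has martingale dimension one, whatever the dimension of the ambient cube. This was previously known when the spectral dimension is less than two.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the martingale dimension of Brownian motion on the generalized Sierpi\'nski carpets of Barlow and Bass \cite{BB89,BB99}. We work with Dirichlet forms \cite{FOT}, and the precise definitions are collected in Section \ref{sec:Preli}.

Let $K \subsetneq [0,1]^d$ be a generalized Sierpi\'nski carpet and $\{Y_t\}_{t \geq 0}$ its Brownian motion, with Dirichlet form $(\cE,\cF)$ and energy measures $\Gamma\Span{f,g}$. The process satisfies sub-Gaussian heat kernel estimates with volume exponent $d_f$ and walk dimension $d_w$, and its spectral dimension is $d_s := 2d_f/d_w$. The \emph{martingale dimension} $d_m$, a notion going back to \cite{MW,DV}, is the least number of martingale additive functionals $M^1,\dots,M^{d_m}$ of finite energy such that every martingale additive functional of finite energy can be written as
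\[
    \sum_{i=1}^{d_m} \int_0^t g_i(Y_s)\, dM^i_s.
\]
By a theorem of Hino \cite{Hino10}, it is also the dimension of the measurable cotangent space defined by the energy measures. For reflected Brownian motion in the solid cube, $d_m = d$.

\begin{question}\label{question}
What is the martingale dimension of Brownian motion on a generalized Sierpi\'nski carpet? Can it exceed one when $d$ is large?
\end{question}

Kusuoka \cite{Kusuoka} discovered that $d_m = 1$ on the Sierpi\'nski gasket of any dimension, and Hino \cite{Hino08,Hino13} extended this to post-critically finite self-similar sets. On those spaces the harmonic functions on a cell form a finite dimensional space, which is not so on carpets. For carpets, Hino \cite{Hino13} proved
\begin{equation}\label{eq:Hino}
    1 \leq d_m \leq d_s.
\end{equation}
This answers Question \ref{question} when $d_s < 2$, and in particular in the plane. The recent progress concerns general spaces with sub-Gaussian estimates. Eriksson-Bique and Murugan \cite{EM25,EM26} proved that $d_m$ is finite and studied its relation to the volume and walk exponents, and Chen and Murugan \cite{CM26} bounded it by the spectral dimension. An upper bound of this kind cannot decide the question. If $L$ is odd and only the central one of $L^d$ subcubes is removed at each step, then $d_s \to d$ as $L \to \infty$, by the cutting bound for the resistance in \cite{BB99}. As far as we know, $d_m$ had not been computed for any carpet with $d_s \geq 2$.

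Our main result answers Question \ref{question} for all carpets.

\begin{theorem}[Theorem \ref{thm:MainMain}]\label{thm:Main}
Brownian motion on every generalized Sierpi\'nski carpet $K \subsetneq [0,1]^d$, $d \geq 2$, has martingale dimension one.
\end{theorem}

Thus the martingale dimension drops from $d$ to $1$ as soon as one subcube is removed, however small it is. We record two consequences. The first says that a uniformly elliptic operator on a carpet has a scalar coefficient, where in $\R^d$ it would have a matrix. By \cite{GHL03}, it applies to every strongly local regular Dirichlet form with the same reference measure and the same sub-Gaussian estimates as $(\cE,\cF)$.

\begin{corollary}\label{cor:scalar}
Let $\cE'$ be a strongly local Dirichlet form with the same reference measure and domain as $\cE$, and suppose $C^{-1}\cE \leq \cE' \leq C\cE$. Then there is a Borel function $\kappa : K \to [C^{-1},C]$ such that
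\[
    \cE'(f,g) = \int_K \kappa \, d\Gamma\Span{f,g} \quad \text{for all } f,g \in \cF.
\]
\end{corollary}

The second concerns the reflected diffusions for which Anttila \cite{Anttila}, extending the work of Murugan \cite{Murugan24}, established sub-Gaussian heat kernel estimates.

\begin{corollary}\label{cor:reflected}
The reflected diffusion on any inner uniform domain of a generalized Sierpi\'nski carpet has martingale dimension one.
\end{corollary}

In \cite{Anttila,Murugan24}, information passes from the ambient diffusion to a subdomain. Our proof goes the other way: it uses the boundary behavior on a uniform subdomain, and the reflected diffusions on the cells, to study the ambient diffusion.

If $d_m \geq 2$, a blow-up produces a non-constant complex harmonic function $h$ with $\Gamma\Span{h,h} = 0$, an analogue of $x_1 + ix_2$. This reduction is due to Hino \cite{Hino13}, and it parallels the dark subspaces of Maassen and K\"ummerer \cite{MK}. The new result is that no such function exists (Theorem \ref{thm:rigidity}). The obstacle is that nothing is explicitly known about harmonic functions near a point which is typical for the energy measure. We look instead at a countable set of highly symmetric points, the \emph{star vertices}, and proceed in three steps.
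\begin{enumerate}
    \item At a star vertex, a harmonic function has a derivative $a \in \C^d$ with respect to certain harmonic coordinates $\Phi = (\Phi_1,\dots,\Phi_d)$. The resulting first order expansion is valid modulo a term which is invariant under all symmetries of the vertex (Proposition \ref{prop:expansion}).
    \item A harmonic function whose derivative vanishes at every star vertex is locally constant (Proposition \ref{prop:unique}).
    \item If $\Gamma\Span{h,h} = 0$ and $a \neq 0$, then the invariant term is negligible and the symmetries force $\Gamma\Span{\Phi_i,\Phi_j} = \delta_{ij}\Gamma\Span{\Phi_1}$. This gives $d_m \geq d$, contrary to \eqref{eq:Hino}.
\end{enumerate}
The first two steps rely on the boundary Harnack principle of \cite{Lierl,BM19,Chen}. The use of reflections and folding on carpets comes from \cite{BB89,BB99,BBKT}, and Kajino \cite{Kajino23} used it in a related spirit to prove $d_w > 2$.

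\subsection*{Organization of the paper}
Section \ref{sec:Preli} fixes the terminology and states the results we quote.

Section \ref{sec:aux} contains the geometric lemmas, and the construction of normal derivatives and harmonic coordinates.

The three steps above are carried out in Section \ref{sec:MainThm}, where we also prove Theorem \ref{thm:Main} and its corollaries.

\section{Preliminary}\label{sec:Preli}

\subsection{Generalized Sierpi\'nski carpets}
Fix integers $d \geq 2$ and $L \geq 3$, and a non-empty proper subset $S \subsetneq \{0,\dots,L-1\}^d$. Let $\psi_s(x) := (x+s)/L$, and let $K$ be the non-empty compact set with $K = \bigcup_{s \in S}\psi_s(K)$. For $s_1,\dots,s_n \in S$, the images of $[0,1]^d$ and $K$ under $\psi_{s_1}\circ\dots\circ\psi_{s_n}$ are called a \emph{cube} and a \emph{cell} of level $n$. Two cubes of the same level, and the corresponding cells, are \emph{adjacent} if the cubes share a $(d-1)$-dimensional face.

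\begin{definition}\label{def:GSC}
The set $K$ is a \emph{generalized Sierpi\'nski carpet} if the following hold.
\begin{enumerate}[label=(C\arabic*)]
    \item The union of the cubes of level one is invariant under all isometries of $[0,1]^d$.
    \item This union is connected.
    \item If $s,t \in S$ and $\abs{s-t}_\infty = 1$, there are $s = s_0,\dots,s_m = t$ in $S$ with $m = \abs{s-t}_1$ and $\abs{s_i - s_{i-1}}_1 = 1$ for all $i$.
    \item $(k,0,\dots,0) \in S$ for $k = 0,\dots,L-1$.
\end{enumerate}
\end{definition}

See \cite{Kajino10} for the equivalence of (C3) with the non-diagonality condition of \cite{BBKT}. From now on $K$ is a generalized Sierpi\'nski carpet. It is path connected, it is invariant under the isometries of $[0,1]^d$, and it contains the edges of every cube. Any two cubes of level one are joined by a chain of adjacent ones. Cells of the same level whose cubes meet are obtained from one another by reflections in grid hyperplanes, so the intersection of $K$ with a cube is the corresponding cell.

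We use the Euclidean metric and write $B(x,r)$ for open balls in $K$. The normalized Hausdorff measure $\mu$ of dimension $d_f := \log \#S/\log L < d$ satisfies $\mu(B(x,r)) \asymp r^{d_f}$ for $0 < r \leq 1$.

\subsection{Dirichlet forms}
The following theorem combines results of \cite{BB99,KZ,BBKT,Hino13}; see also \cite{Kajino23} and the new construction in \cite{Murugan26}.

\begin{theorem}\label{thm:BM}
There are $\varrho > 0$ and a non-zero strongly local regular Dirichlet form $(\cE,\cF)$ on $L^2(K,\mu)$, unique up to a constant factor, with the following properties. Put $\cC := \cF \cap C(K)$.
\begin{enumerate}
    \item If $f \in \cC$ and $\sigma$ is an isometry of $[0,1]^d$, then $f \circ \sigma \in \cC$ and $\cE(f\circ\sigma) = \cE(f)$.
    \item A function $f \in C(K)$ lies in $\cC$ if and only if $f\circ\psi_s \in \cC$ for all $s \in S$, and then $\cE(f) = \varrho\sum_{s \in S}\cE(f\circ\psi_s)$.
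    \item The number $d_w$ defined by $\varrho = L^{d_w-d_f}$ satisfies $d_w \geq 2$. For $0 < t \leq 1$, the heat kernel $p_t(x,y)$ is bounded above and below by expressions of the form
    \[
        c_1 t^{-d_f/d_w}\exp\Big(-c_2\big(\abs{x-y}^{d_w}/t\big)^{1/(d_w-1)}\Big).
    \]
\end{enumerate}
\end{theorem}

The associated diffusion is \emph{Brownian motion} on $K$. Note that
\begin{equation}\label{eq:ds}
    d_s = 2d_f/d_w \leq d_f < d.
\end{equation}
The energy measures are determined for $f,\eta \in \cC$ by
\begin{equation}\label{eq:EM}
    \int_K \eta \, d\Gamma\Span{f,f} = \cE(f,f\eta) - \tfrac12\cE(f^2,\eta),
\end{equation}
and in general by polarization and continuity. We use their locality and the Leibniz and chain rules freely \cite[Section 3.2]{FOT}. For complex functions, $\cE(f,g)$ and $\Gamma\Span{f,g}$ are extended \emph{bilinearly}, and we write
\[
    \cE(f) := \cE(f,\bar f), \qquad \Gamma\Span{f} := \Gamma\Span{f,\bar f}.
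\]
The total variation satisfies $\abs{\Gamma\Span{f,g}}(E)^2 \leq \Gamma\Span{f}(E)\,\Gamma\Span{g}(E)$ for Borel sets $E$.

A \emph{complex} is a finite union $X$ of translates $z + K$ with $z \in \Z^d$, which we call its cells. Let $\cC(X)$ consist of the continuous functions on $X$ whose restriction to each cell is a translate of a function in $\cC$. Their energy and energy measures are defined by summing over the cells.

\begin{remark}\label{rem:transport}
By Theorem \ref{thm:BM}-(2) and \eqref{eq:EM}, dilation by $L^n$ identifies $\cC$ with $\cC(L^nK)$ and multiplies all energy measures by $\varrho^{-n}$. By Theorem \ref{thm:BM}-(1), isometries which preserve $\Z^d$ preserve energy measures. Hence, if a composition of such maps identifies two open subsets of complexes cell by cell, it identifies their functions of locally finite energy and, up to a constant factor, their energy measures. We use this to transfer results from $K$ to open subsets of complexes.
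\end{remark}

\subsection{Harmonic functions}
Let $O \subseteq K$ be open. Functions in $\cF$ are taken to be quasicontinuous. We write $\cF^0(O)$ for the closure of $\cC \cap C_c(O)$ in $\cF$, which consists of the functions vanishing quasi-everywhere (q.e.) outside $O$. The space $\cF_{\loc}(O)$ consists of the functions which agree with an element of $\cF$ on each relatively compact open subset of $O$.

A function $u \in \cF_{\loc}(O)$ is \emph{harmonic} if $\cE(u,\eta) = 0$ for all $\eta \in \cC \cap C_c(O)$. A real $u \in \cF_{\loc}(O)$ is \emph{subharmonic} if $\cE(u,\eta) \leq 0$ for all such $\eta \geq 0$, and \emph{superharmonic} if $-u$ is subharmonic. These properties are local, by a partition of unity.

The following are standard consequences of Theorem \ref{thm:BM}-(3); see \cite{BB99,BBK,GHL15}. There are $A,C \geq 1$ and $\alpha,r_0 > 0$ such that for $x \in K$ and $0 < r < r_0$:
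\begin{enumerate}[label=(H\arabic*)]
    \item The Poincar\'e inequality holds, so only constants have zero energy. Moreover, $\norm{f}_{L^2}^2 \leq Cr^{d_w}\cE(f)$ for $f \in \cF^0(B(x,r))$.
    \item The elliptic Harnack inequality holds, and harmonic functions are continuous. A non-negative superharmonic function on a connected open set is either zero or locally bounded below by a positive constant.
    \item If $u$ is harmonic in $B(x,Ar)$ and $y,z \in B(x,r)$, then
    \[
        \abs{u(y)-u(z)}^2 \leq C\Big(\frac{\abs{y-z}}{r}\Big)^{\alpha} r^{d_w-d_f}\,\Gamma\Span{u}(B(x,Ar)).
    \]
\end{enumerate}
If $K \setminus O$ has positive measure, (H1) implies that the comparison principle holds in $O$. It also implies that each $f \in \cF$ has a unique \emph{harmonic replacement} $u \in f + \cF^0(O)$, which is harmonic in $O$.

If $u$ is bounded on $O$, and either harmonic or non-negative and subharmonic, then testing with $\eta^2\bar u$ gives
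\begin{equation}\label{eq:Cacc}
    \int \eta^2 \, d\Gamma\Span{u} \leq 4\,\cE(\eta)\sup_O\abs{u}^2 \quad \text{for real } \eta \in \cC \cap C_c(O).
\end{equation}
Therefore uniform limits of harmonic functions are harmonic, and the energy measures converge in total variation on compact subsets.

\subsection{Uniform domains}
A non-empty open set $\Omega \subsetneq K$ is a \emph{uniform domain} if there is $C \geq 1$ such that any $x,y \in \Omega$ are joined by a curve $\gamma \subseteq \Omega$ with
\[
    \diam(\gamma) \leq C\abs{x-y}, \qquad \min\{\abs{z-x},\abs{z-y}\} \leq C\dist(z,K\setminus\Omega) \ \text{ for } z \in \gamma.
\]
By (H2), Chen's boundary Harnack principle applies. See \cite{Lierl,BM19} for the earlier versions on inner uniform domains.

\begin{theorem}[Theorem 1.1 \cite{Chen}]\label{thm:BHP}
For a uniform domain $\Omega$ there are $A_0,C_0 > 1$ and $r_1 > 0$ with the following property. Let $\xi \in \partial\Omega$, $0 < r < r_1$ and $B := B(\xi,A_0r)$. Let $u,v \in \cF_{\loc}(B)$ be bounded, harmonic in $B \cap \Omega$ and zero q.e.\ on $B \setminus \Omega$. If $u \geq 0$ and $v > 0$ in $B \cap \Omega$, then
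\[
    \sup_{B(\xi,r)\cap\Omega} \frac{u}{v} \leq C_0 \inf_{B(\xi,r)\cap\Omega}\frac{u}{v}.
\]
\end{theorem}

\subsection{Martingale dimension}
For real $f_1,\dots,f_k \in \cF$ and a finite measure $\nu$ with $\Gamma\Span{f_i} \ll \nu$ for all $i$, consider the non-negative definite matrix
\begin{equation}\label{eq:matrix}
    \Big(\frac{d\Gamma\Span{f_i,f_j}}{d\nu}\Big)_{i,j=1}^k.
\end{equation}
The \emph{index} of $(\cE,\cF)$ is the least $m$ such that all these matrices have rank at most $m$ $\nu$-almost everywhere. We quote two theorems of Hino.

\begin{theorem}[\cite{Hino10,Hino13}]\label{thm:Hino}
The martingale dimension of a strongly local regular Dirichlet form equals its index. For Brownian motion on a generalized Sierpi\'nski carpet, it satisfies $1 \leq d_m \leq d_s$.
\end{theorem}

\section{Auxiliary lemmas}\label{sec:aux}

Throughout, $F := K \cap \{x_1 = 0\}$ and $\Omega := K \setminus F$. We begin with the geometry. The first lemma is known; see \cite{Kajino10}.

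\begin{lemma}\label{lemma:chain}
Two intersecting cubes of level $n$ are joined by a chain of adjacent cubes of level $n$ along which each coordinate changes at most once. In particular, every cube of the chain contains the intersection of the two cubes.
\end{lemma}

\begin{proof}
For $n = 1$ this is (C3). Let $Q,Q'$ be intersecting cubes of level $n$, and assume inductively that their parents of level $n-1$ are equal or joined by such a chain. Reflect $Q'$ in the grid hyperplanes which separate the two parents. By (C1), the result is a cube $Q''$ in the parent of $Q$. It has the position of $Q$ in the coordinates where the parents differ, and the position of $Q'$ in the others. Join $Q$ to $Q''$ by (C3). Then reflect $Q''$ successively across the common faces in the chain of parents. Since $Q''$ touches each of these hyperplanes, every step leads to an adjacent cube, and the last one is $Q'$.
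\end{proof}

\begin{lemma}\label{lemma:uniform}
The set $\Omega$ is a uniform domain.
\end{lemma}

\begin{proof}
Call a vertex of a cube \emph{free} if its first coordinate is positive. The free vertices of a cube of level $k$ are connected by edges lying in $K \cap \{x_1 \geq L^{-k}\}$, and adjacent cubes share a free vertex. So any two free vertices in a chain of adjacent cubes of level $k$ are joined by a curve in $K \cap \{x_1 \geq L^{-k}\}$ which stays in the chain.

Let $x,y \in \Omega$ be distinct. Let $n \geq 0$ be maximal with $\abs{x-y}_\infty < L^{-n}$, or $n = 0$ if $\abs{x-y}_\infty = 1$. Choose nested cubes $Q_k \ni x$ of levels $k \geq n$, and $m \geq n$ such that $Q_m$ does not meet $\{x_1 = 0\}$. Join $x$ to a vertex of $Q_m$ inside the cell $K \cap Q_m$. For $k = m,\dots,n+1$, continue from a free vertex of $Q_k$ to a free vertex of $Q_{k-1}$ inside $K \cap Q_{k-1} \cap \{x_1 \geq L^{-k}\}$. Every point $z$ of the resulting curve satisfies $\abs{z-x} \leq L\sqrt d\, z_1$.

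Do the same for $y$. The two cubes of level $n$ intersect, so by Lemma \ref{lemma:chain} the two endpoints can be joined in $K \cap \{x_1 \geq L^{-n}\}$. The whole curve has diameter at most $2\sqrt d L^{-n} \leq 2\sqrt d L\abs{x-y}$. Since $z_1 \leq \dist(z,F)$, it has the required properties.
\end{proof}

We now introduce the \emph{star}
\[
    K^* := \bigcup_{z \in \{-1,0\}^d}(z+K), \qquad U := K^* \cap (-1,1)^d, \qquad U^+ := U \cap \{x_1 \geq 0\}.
\]
Here $U^+$ is regarded as an open subset of the complex $K^* \cap \{x_1 \geq 0\}$. The group $G$ of signed permutations of the coordinates acts on $U$ and preserves energy measures. Since the corner cubes are present, the sets $L^{-n}U$ are open neighborhoods of $0$ in $U$, each similar to $U$ in the sense of Remark \ref{rem:transport}.

\begin{definition}
A point $v \in K$ is a \emph{star vertex} if, for some $n$, it is a common vertex of $2^d$ cubes of level $n$. For every $m \geq n$, the map $x \mapsto v + L^{-m}x$ then identifies $U$ with an open neighborhood of $v$ in $K$.
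\end{definition}

\begin{lemma}\label{lemma:star}
Let $v_* := (0,L^{-1},L^{-2},\dots,L^{1-d}) \in F$.
\begin{enumerate}
    \item The map $x \mapsto v_* + L^{1-d}x$ identifies $U^+$ with an open neighborhood of $v_*$ in $K$.
    \item If $Q,Q'$ are adjacent cells, then the star vertices in the relative interior of the common face of their cubes are dense in $Q \cap Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider any of the $2^{d-1}$ grid cubes of side $L^{1-d}$ in $[0,1]^d$ which contain $v_*$. At level $k$, all its base $L$ digits are $0$ or $L-1$, except possibly that of coordinate $k+1$. Such digit vectors belong to $S$ by (C1) and (C4). This proves (1).

For (2), let $\xi \in Q \cap Q'$. Take a small subcell of $Q$ containing $\xi$. Its mirror image in the common face is a subcell of $Q'$. By (1), the copy of $v_*$ on the face between these two subcells is a star vertex.
\end{proof}

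In particular star vertices exist, so the results of Section \ref{sec:Preli} hold in $U$. Similarly, results about $K$ near $v_* \in F$ hold in $U^+$ near $0$. We turn to potential theory.

\begin{lemma}\label{lemma:sub}
If $w \geq 0$ is continuous on an open set $O$ and harmonic in $\{w > 0\}$, then $w \in \cF_{\loc}(O)$ and $w$ is subharmonic in $O$.
\end{lemma}

\begin{proof}
For $t > 0$, the function $(w-t)^+$ is locally either zero or the positive part of a harmonic function. Hence it is subharmonic. By \eqref{eq:Cacc}, its energy is locally bounded as $t \downarrow 0$, and the claim follows by weak compactness.
\end{proof}

Let $b \in \cF$ be the minimizer of $\cE$ among the functions with $b = 0$ q.e.\ on $F$ and $b = 1$ q.e.\ on $\{x_1 \geq 1/2\}$. Then $0 \leq b \leq 1$, and $b$ is superharmonic in $\Omega$ and harmonic in $\{0 < x_1 < 1/2\}$. It is positive in $\Omega$ by (H2). By uniqueness, it is invariant under the isometries of the cube which preserve the coordinate $x_1$. Let $\tilde b$ be its extension to $K^*$ which is odd in $x_1$ and even in the other coordinates.

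\begin{lemma}\label{lemma:b}
The function $\tilde b$ is harmonic in $U \cap \{\abs{x_1} < 1/2\}$. Consequently, $b$ is continuous on $K \cap \{x_1 < 1/2\}$ and vanishes on $F$.
\end{lemma}

\begin{proof}
Since $b \in \cF^0(\Omega)$, it is a limit in $\cF$ of uniformly bounded functions in $\cC$ vanishing on $F$. Their extensions form a Cauchy sequence in $\cC(K^*)$, so $\tilde b \in \cF_{\loc}(U)$. For a test function $\eta$ supported in $U \cap \{\abs{x_1} < 1/2\}$,
\[
    \cE(\tilde b,\eta) = \cE\Big(b, \sum_{\varepsilon \in \{\pm1\}^d}\varepsilon_1\,(\eta\circ\varepsilon)|_K\Big) = 0,
\]
because the sum vanishes on $F$ and on $\{x_1 \geq 1/2\}$. Here $\varepsilon$ acts by changing the signs of the coordinates. By (H2), $\tilde b$ is continuous, and being odd it vanishes where $x_1 = 0$. The symmetries $x_j \mapsto 1-x_j$, $j \geq 2$, give the continuity of $b$ on the remaining faces.
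\end{proof}

For an open set $O \subseteq K$, let $\cH_0(O)$ be the space of continuous functions in $\cF_{\loc}(O)$ which vanish on $O \cap F$ and are harmonic in $O \setminus F$.

\begin{lemma}\label{lemma:normal}
Let $O \subseteq K$ be open and $\xi \in O \cap F$.
\begin{enumerate}
    \item If $w$ is as in Lemma \ref{lemma:sub} and vanishes on $O \cap F$, then $w \leq Cb$ near $\xi$ for some $C$.
    \item If $g \in \cH_0(O)$, there are $\gamma > 0$ and a number $\partial g(\xi)$ such that
    \[
        g(x)/b(x) = \partial g(\xi) + O(\abs{x-\xi}^\gamma) \quad \text{as } x \to \xi \text{ in } \Omega.
    \]
    The function $\partial g$ is continuous on $O \cap F$. It is positive if $g > 0$ in $O \setminus F$.
    \item If $g \in \cH_0(O)$ and $\partial g = 0$ on $O \cap F$, then $g$ is harmonic in $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $O \subseteq \{x_1 < 1/2\}$ and that $g$ is real.

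(1) After multiplying by a cutoff function equal to one near $\xi$, we may assume $w \in \cF$. Let $u$ be the harmonic replacement of $w$ in $B(\xi,r) \setminus F$, with $r$ small. Then $u \geq w$ by comparison, and $u = 0$ q.e.\ on $F$. Apply Lemma \ref{lemma:uniform} and Theorem \ref{thm:BHP} to $u$ and $b$.

(2) This is the usual oscillation argument. By (1) applied to $\abs{g}$, the infimum $m(r)$ and supremum $M(r)$ of $g/b$ on $B(\xi,r) \cap \Omega$ are finite for small $r$. Apply Theorem \ref{thm:BHP} with $v = b$ to $g - m(A_0r)b$ and to $M(A_0r)b - g$. Adding the two inequalities gives
\[
    M(r) - m(r) \leq \frac{C_0-1}{C_0+1}\big(M(A_0r) - m(A_0r)\big).
\]
Iteration gives the limit and the rate. Since the limit exists at every point of $O \cap F$, it is continuous there. Positivity follows from Theorem \ref{thm:BHP}.

(3) Let $\delta > 0$. The inequality $\abs{g} \leq \delta b$ holds in an open neighborhood of $O \cap F$. By Lemma \ref{lemma:sub}, the functions $\delta b \pm g$ are subharmonic in that neighborhood. They are harmonic in $O \setminus F$, hence subharmonic in $O$. For $0 \leq \eta \in \cC \cap C_c(O)$ we obtain $\abs{\cE(g,\eta)} \leq \delta\abs{\cE(b,\eta)}$. Let $\delta \to 0$.
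\end{proof}

The last lemma of this section provides the harmonic coordinates.

\begin{lemma}\label{lemma:coord}
There are $\lambda > 0$ and a bounded map $\Phi = (\Phi_1,\dots,\Phi_d) : U \to \R^d$ with harmonic components such that
\begin{enumerate}
    \item $\Phi(x/L) = \lambda\Phi(x)$ for all $x \in U$;
    \item $\Phi\circ\sigma = \sigma\circ\Phi$ for all $\sigma \in G$;
    \item $\Phi_j(x)$ has the sign of $x_j$. In particular, $\Phi$ vanishes only at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $x \mapsto b(x/L)$ belongs to $\cH_0(K \cap [0,1)^d)$ and is positive off $F$. By Lemma \ref{lemma:normal}-(2) at $\xi = 0$, there is $\lambda > 0$ with
\[
    b(x/L) = \lambda b(x)\big(1 + O(\abs{x}^\gamma)\big) \quad \text{as } x \to 0.
\]
For $n \geq 1$, the functions $b_n(x) := \lambda^{-n}\tilde b(L^{-n}x)$ are bounded and harmonic in $U$ by Lemma \ref{lemma:b}. They have the sign of $x_1$, and $b_{n+1} = b_n(1 + O(L^{-n\gamma}))$ uniformly on $U$. Hence they converge uniformly to a harmonic function $\Phi_1$ which has the sign of $x_1$ and satisfies (1). It is odd in $x_1$, and invariant under the elements of $G$ which preserve $x_1$. Define $\Phi_j$ from $\Phi_1$ by exchanging $x_1$ and $x_j$.
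\end{proof}

\section{Main theorem}\label{sec:MainThm}

By Theorem \ref{thm:Hino}, the following statement implies Theorem \ref{thm:Main}.

\begin{theorem}[Theorem \ref{thm:Main}]\label{thm:MainMain}
The index of $(\cE,\cF)$ is one. That is, every matrix of the form \eqref{eq:matrix} has rank at most one $\nu$-almost everywhere.
\end{theorem}

\subsection{Derivatives at star vertices}
For a function $h$ on $U$, define
\[
    T_nh(x) := \lambda^{-n}h(L^{-n}x), \qquad Ph := \frac{1}{\#G}\sum_{\sigma \in G} h\circ\sigma.
\]
These operators preserve harmonicity and commute with the action of $G$, and $T_n\Phi_j = \Phi_j$. Let $\sigma_j \in G$ be the reflection in $\{x_j = 0\}$.

\begin{proposition}\label{prop:expansion}
Let $h$ be a bounded harmonic function on $U$. Then the limits
\begin{equation}\label{eq:a}
    a_j := \lim_{x \to 0,\ x_j \neq 0} \frac{h(x) - h(\sigma_jx)}{2\Phi_j(x)}, \qquad j = 1,\dots,d,
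\end{equation}
exist, and $T_n(h - Ph) \to a\cdot\Phi := \sum_j a_j\Phi_j$ uniformly on $U$.
\end{proposition}

\begin{proof}
We may assume that $h$ is real. Put $h^{(j)} := (h - h\circ\sigma_j)/2$. Identify $U^+$ with a neighborhood of $v_*$ by Lemma \ref{lemma:star}. Then $h^{(1)}$ and $\Phi_1$ belong to $\cH_0(U^+)$, and $\partial\Phi_1(v_*) > 0$. So $a_1$ exists by Lemma \ref{lemma:normal}-(2). By symmetry all the limits \eqref{eq:a} exist, and $T_nh^{(j)} \to a_j\Phi_j$ uniformly.

For $J \subseteq \{1,\dots,d\}$, let $P_J$ be the projection onto the functions which are odd in $x_j$ for $j \in J$ and even in the other coordinates. If $j \in J$, then
\[
    T_nP_Jh = P_JT_nh^{(j)} \to a_jP_J\Phi_j.
\]
The limit is $a_j\Phi_j$ if $J = \{j\}$, and zero otherwise. Hence $T_n(h - e) \to a\cdot\Phi$, where $e := P_\emptyset h$.

It remains to prove $T_n(e - Ph) \to 0$. The function $Ph$ is the average of $e\circ\pi$ over the permutations $\pi$ of the coordinates. Writing $\pi$ as a product of transpositions and telescoping, we see that $e - Ph$ is a finite sum of bounded harmonic functions $g$ which are even in every coordinate and odd under some transposition. It suffices to show $T_ng \to 0$ when the transposition exchanges $x_1$ and $x_2$.

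Such a function $g$ vanishes where $\abs{x_1} = \abs{x_2}$. Therefore
\[
    w := \abs{g}\,\mathbf{1}_{\{x_1 > \abs{x_2}\}}
\]
is continuous, and it is subharmonic in $U^+$ by Lemma \ref{lemma:sub}. By the symmetries of $g$, we have $\sup_U\abs{T_ng} = \sup_U T_nw$. Let $V := L^{-1}U \cap \{x_1 > 0\}$. By Lemma \ref{lemma:normal}-(1) and $\partial\Phi_1(v_*) > 0$, there are $n_0$ and $\Lambda$ with $T_{n_0}w \leq \Lambda\Phi_1$ on $V$.

We improve this bound with a barrier. By Lemma \ref{lemma:uniform}, all points of $V$ near $0$ lie in one component of $V$. The points $(L^{-m-1},L^{-m},0,\dots,0)$ lie on edges of cubes, so this component contains a small closed ball $B' \subseteq \{0 < x_1 < \abs{x_2}\}$. Let $u \in \cF^0(V)$ be the equilibrium potential of $B'$ in $V$. Near $0$, it is harmonic in $V$, and positive there by (H2). By Theorem \ref{thm:BHP}, there are $c > 0$ and $k \geq 1$ such that
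\[
    u \geq c\,\Phi_1 \quad \text{on } L^{-k}V.
\]
Put $c' := \min_{B'}\Phi_1 > 0$, and decrease $c$ so that $cc' < 1$.

Suppose that $T_nw \leq \Lambda'\Phi_1$ on $V$. Then $\Lambda'\Phi_1 - T_nw$ is non-negative and superharmonic in $V$. It is at least $\Lambda'c'$ on $B'$, because $T_nw$ vanishes there. By comparison it is at least $\Lambda'c'u$ on $V$. Thus $T_nw \leq (1-cc')\Lambda'\Phi_1$ on $L^{-k}V$, that is,
\[
    T_{n+k}w \leq (1-cc')\Lambda'\Phi_1 \quad \text{on } V.
\]
Iterating from $n = n_0$ gives $\sup_U T_nw \to 0$.
\end{proof}

If $h$ is harmonic near a star vertex $v$, we apply Proposition \ref{prop:expansion} to $h(v + L^{-m}\,\cdot)$ with $m$ large, and call $a$ the \emph{derivative} of $h$ at $v$. Changing $m$ multiplies $a$ by a power of $\lambda$, so its vanishing is well defined.

\begin{proposition}\label{prop:unique}
Let $h$ be harmonic in an open set $O \subseteq K$. If the derivative of $h$ vanishes at every star vertex in $O$, then $h$ is locally constant.
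\end{proposition}

\begin{proof}
Fix $n$, and dilate $K$ to the complex $L^nK$, keeping the names $h$ and $O$. Each cell $Q$ of this complex carries its own copy of $(\cE,\cF)$, which is the form of the reflected diffusion on $Q$. We claim that, for every cell $Q$ and $x \in O \cap Q$, the restriction $h|_Q$ is harmonic near $x$ with respect to that form.

The claim implies the proposition. If $Q \subseteq O$, then $h|_Q$ is harmonic on all of $Q$ and can be tested against $\bar h|_Q$. So it has zero energy and is constant. For large $n$, the cells containing a given point of $O$ lie in $O$ and form a neighborhood of that point.

We prove the claim by induction on the number $k$ of integer coordinates of $x$. For $k = 0$, the cell $Q$ is a neighborhood of $x$ and there is nothing to prove. Let $k \geq 1$. After an isometry preserving $\Z^d$, we may assume
\[
    Q = K, \qquad x_1 = \dots = x_k = 0, \qquad 0 < x_j < 1 \ \text{ for } j > k.
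\]
The cells containing $x$ are $\varepsilon K$, where $\varepsilon$ ranges over a subset $\Sigma$ of $\{\pm1\}^k \times \{1\}^{d-k}$. By Lemma \ref{lemma:chain}, $\Sigma$ is connected under changes of a single sign. Let $N$ be a small ball around $x$ in the cell $K$, and put $h_\varepsilon := h\circ\varepsilon$ on $N$. By the induction hypothesis, each $h_\varepsilon$ is harmonic in $N \setminus Z$, where $Z := \{y : y_1 = \dots = y_k = 0\}$.

Let $\eta \in \cC \cap C_c(N)$. The function equal to $\eta\circ\varepsilon$ on $\varepsilon K$ for $\varepsilon \in \Sigma$, and to zero on the other cells, is continuous. It is thus a test function for $h$, and
\begin{equation}\label{eq:sumflux}
    \sum_{\varepsilon \in \Sigma}\cE(h_\varepsilon,\eta) = 0.
\end{equation}

Suppose that $\varepsilon,\varepsilon' \in \Sigma$ differ in exactly one sign. After permuting the coordinates, it is the first one. The function $g := h_\varepsilon - h_{\varepsilon'}$ vanishes on $N \cap F$, which contains $N \cap Z$. Hence $g \in \cH_0(N)$. By Lemma \ref{lemma:star}-(2), for a dense set of $\xi \in N \cap F$ the point $\varepsilon\xi$ is a star vertex in the relative interior of the face between $\varepsilon K$ and $\varepsilon'K$. Near such a point, $g$ is twice the odd part of $h$ with respect to this face. The copy of $\Phi_1$ at $\xi$ is comparable to $b$ near $\xi$ by Lemma \ref{lemma:normal}-(2), so the hypothesis and \eqref{eq:a} give $\partial g(\xi) = 0$. Since $\partial g$ is continuous, it vanishes on all of $N \cap F$, including $N \cap Z$. By Lemma \ref{lemma:normal}-(3), $g$ is harmonic in $N$, that is,
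\[
    \cE(h_\varepsilon,\eta) = \cE(h_{\varepsilon'},\eta).
\]
As $\Sigma$ is connected, all terms in \eqref{eq:sumflux} are equal. Hence they all vanish, which completes the induction.
\end{proof}

\subsection{Conformal harmonic functions}
We call a complex harmonic function $h$ \emph{conformal} if $\Gamma\Span{h,h} = 0$. For $h = h_1 + ih_2$, this means $\Gamma\Span{h_1} = \Gamma\Span{h_2}$ and $\Gamma\Span{h_1,h_2} = 0$. Equivalently, $h^2$ is also harmonic.

\begin{theorem}\label{thm:rigidity}
Every conformal harmonic function on an open subset of $K$ is locally constant.
\end{theorem}

\begin{proof}
Suppose not. By Proposition \ref{prop:unique}, there is a bounded conformal harmonic function $h$ on $U$ with $h(0) = 0$ and derivative $a \neq 0$ at the origin. Write
\[
    T_nh = u_n + r_n, \qquad u_n := T_nPh, \qquad m_n := \sup_U\abs{u_n}.
\]
Then $u_n$ is $G$-invariant and $u_n(0) = 0$. By Proposition \ref{prop:expansion}, $r_n \to \ell := a\cdot\Phi$ uniformly on $U$. Let $U_0 := K^* \cap [-1/2,1/2]^d$.

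\smallskip
\emph{Step 1: $u_n$ is almost orthogonal to every $\Phi_j$.}
Put $r_n^-(x) := r_n(-x)$, so that $r_n^- \to -\ell$. Both $u_n + r_n$ and $u_n + r_n^-$ are conformal. Subtracting the two identities gives
\[
    2\Gamma\Span{u_n, r_n - r_n^-} = \Gamma\Span{r_n^-,r_n^-} - \Gamma\Span{r_n,r_n}.
\]
By \eqref{eq:Cacc}, the right side tends to zero in total variation on $U_0$. The same inequality gives $\Gamma\Span{r_n - r_n^- - 2\ell}(U_0) \to 0$ and $\Gamma\Span{u_n}(U_0) \leq Cm_n^2$. By the Cauchy--Schwarz inequality,
\[
    \abs{\Gamma\Span{u_n,\ell}}(U_0) = o(1)(1+m_n).
\]
Since $u_n$ and $U_0$ are $G$-invariant, this also holds with $\ell\circ\sigma = (\sigma^{-1}a)\cdot\Phi$ in place of $\ell$, for each $\sigma \in G$. The vectors $\sigma^{-1}a$ span $\C^d$, because $a \neq 0$. Therefore
\begin{equation}\label{eq:orth}
    \abs{\Gamma\Span{u_n,\Phi_j}}(U_0) = o(1)(1+m_n), \qquad j = 1,\dots,d.
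\end{equation}

\smallskip
\emph{Step 2: $m_n \to 0$.}
By Lemma \ref{lemma:coord}-(3), $\abs{\Phi}$ has a positive minimum on the compact set $K^* \cap \{\abs{x}_\infty = 1/2\}$. Choose a smooth $\theta : \R^d \to [0,1]$ which equals one near $0$ and is supported where $\abs{y}$ is less than this minimum. Define $\chi := \theta\circ\Phi$ on $U_0$ and $\chi := 0$ elsewhere. Then $\chi \in \cC(K^*) \cap C_c(U)$, and $\chi = 1$ on $L^{-k}U$ for some $k$. Testing the harmonicity of $u_n$ with $\chi\bar u_n$ gives
\[
    \int \chi \, d\Gamma\Span{u_n} = -\sum_{j=1}^d \int_{U_0} \bar u_n\,(\partial_j\theta\circ\Phi)\, d\Gamma\Span{u_n,\Phi_j}.
\]
By \eqref{eq:orth}, it follows that
\[
    \Gamma\Span{u_n}(L^{-k}U) = o(1)(1+m_n)^2.
\]
By (H3) and $u_n(0) = 0$, there are $l > k$ and $C$, independent of $n$, such that
\[
    \lambda^{2l}m_{n+l}^2 = \sup_{L^{-l}U}\abs{u_n}^2 \leq C\,\Gamma\Span{u_n}(L^{-k}U).
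\]
Thus $m_{n+l} \leq \delta_n(1+m_n)$ with $\delta_n \to 0$. This implies first that $m_n$ is bounded, and then that $m_n \to 0$.

\smallskip
\emph{Step 3: the coordinates are orthonormal.}
By Step 2, $T_nh \to \ell$ uniformly. Hence $\ell$ is conformal, and so is $\ell\circ\sigma$ for every $\sigma \in G$. Fix a Borel set $E \subseteq U_0$ and put $M_{ij} := \Gamma\Span{\Phi_i,\Phi_j}(E)$. For all signs $\varepsilon_i$ and all permutations $\pi$,
\[
    \sum_{i,j}\varepsilon_i\varepsilon_j\,a_{\pi(i)}a_{\pi(j)}M_{ij} = 0.
\]
Averaging over the signs, with the weights $1$ and $\varepsilon_i\varepsilon_j$, we get
\begin{equation}\label{eq:algebra}
    \sum_i a_{\pi(i)}^2M_{ii} = 0, \qquad a_{\pi(i)}a_{\pi(j)}M_{ij} = 0 \quad \text{for } i \neq j.
\end{equation}
For $E = U_0$ we have $M_{ii} > 0$ by (H3), since $\Phi_i$ is not constant near $0$. Averaging the first identity over $\pi$ therefore gives $\sum_i a_i^2 = 0$.

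Since $a \neq 0$, at least two of the $a_i$ are non-zero, and the numbers $a_i^2$ are not all equal. Now let $E$ be arbitrary. The second identity in \eqref{eq:algebra} gives $M_{ij} = 0$ for $i \neq j$. Comparing the first identity for two permutations which differ by a transposition gives $M_{ii} = M_{jj}$. We conclude that
\[
    \Gamma\Span{\Phi_i,\Phi_j} = \delta_{ij}\,\Gamma\Span{\Phi_1} \quad \text{on } U_0, \qquad \Gamma\Span{\Phi_1}(U_0) > 0.
\]

Transfer $\Phi$ to a neighborhood of a star vertex of $K$, and multiply it by a cutoff function equal to one near the copy of $U_0$. We obtain $d$ functions in $\cF$ for which \eqref{eq:matrix} has rank $d$ on a set of positive measure. Hence $d_m \geq d$, which contradicts Theorem \ref{thm:Hino} and \eqref{eq:ds}.
\end{proof}

\begin{remark}
The assumption $K \neq [0,1]^d$ is needed only in the last line of this proof. On the solid cube, $\Phi$ is a multiple of the identity and the conclusion of Step 3 is true.
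\end{remark}

\subsection{Proof of the main theorem}
It remains to produce a conformal harmonic function when the index exceeds one. We give a short version of the blow-up of \cite{Hino13}.

\begin{proof}[Proof of Theorem \ref{thm:MainMain}]
The index is at least one because $\cE \neq 0$. A non-negative definite matrix has rank at most one if its principal $2 \times 2$ minors vanish, so it suffices to consider pairs $f_1,f_2$. Convergence in $\cF$ implies convergence of the entries of \eqref{eq:matrix} in $L^1$ of a common dominating measure. We may therefore take $f_1,f_2$ from the dense subspace of $1$-resolvents of bounded functions. These satisfy
\begin{equation}\label{eq:bddLap}
    \abs{\cE(f_i,\eta)} \leq C\norm{\eta}_{L^1(\mu)} \quad \text{for all } \eta \in \cF.
\end{equation}
Let $\nu := \Gamma\Span{f_1} + \Gamma\Span{f_2}$, and let $M$ be the matrix \eqref{eq:matrix}. Suppose that $M$ is invertible on a set of positive $\nu$-measure.

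By the Besicovitch differentiation theorem in $\R^d$ \cite[Chapter 2]{Mattila}, there is a $\nu$-Lebesgue point $x$ of $M$ at which $M(x)$ is invertible and $\mu(B(x,r))/\nu(B(x,r))$ stays bounded as $r \to 0$. Writing $B_n := B(x,L^{-n})$, we have
\begin{equation}\label{eq:lower}
    \nu(B_n) \geq cL^{-nd_f} \quad \text{for large } n.
\end{equation}
Let $f$ be the linear combination of $f_1,f_2$ with the coefficient vector $M(x)^{-1/2}(1,i)/\sqrt2$. Then
\[
    \Gamma\Span{f}(B_n) = (1+o(1))\,\nu(B_n), \qquad \abs{\Gamma\Span{f,f}}(B_n) = o(\nu(B_n)).
\]
Fix $k$ with $L^k \geq 4\sqrt d A$, where $A$ is from (H3). By \eqref{eq:lower}, there are infinitely many $n$ with
\[
    \nu(B_{n-k}) \leq L^{k(d_f+1)}\nu(B_n),
\]
and we consider only those. Let $g_n$ be the harmonic replacement of $f$ in $B_{n-k}$. By \eqref{eq:bddLap} and (H1),
\[
    \cE(f-g_n) = \cE\big(f,\overline{f-g_n}\big) \leq CL^{-n(d_f+d_w)/2}\,\cE(f-g_n)^{1/2}.
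\]
So $\cE(f-g_n) = o(\nu(B_n))$ by \eqref{eq:lower}, and consequently
\begin{equation}\label{eq:gn}
\begin{gathered}
    \Gamma\Span{g_n}(B_n) = (1+o(1))\,\nu(B_n), \qquad \Gamma\Span{g_n}(B_{n-k}) \leq C\nu(B_n),\\
    \abs{\Gamma\Span{g_n,g_n}}(B_{n-k}) = o(\nu(B_n)).
\end{gathered}
\end{equation}

Choose $z_n \in \Z^d$ with $\abs{L^nx - z_n}_\infty \leq 1/2$. The cells of the complex $L^nK - z_n$ inside $[-3,3]^d$ can form only finitely many patterns. After passing to a subsequence, they form a fixed complex $X$. Let $W := X \cap (-3,3)^d$. The map $y \mapsto L^{-n}(y+z_n)$ identifies $W$ with an open subset of $B(x,4\sqrt dL^{-n})$, and the image of $X \cap [-2,2]^d$ contains $B_n$. Define harmonic functions on $W$ by
\[
    h_n(y) := \Big(\frac{\varrho^n}{\nu(B_n)}\Big)^{1/2}\Big(g_n\big(L^{-n}(y+z_n)\big) - g_n(x)\Big).
\]
By (H3), \eqref{eq:gn} and $\varrho = L^{d_w-d_f}$, they are uniformly bounded and uniformly H\"older continuous. A subsequence converges uniformly to a harmonic function $h$ on $W$. By \eqref{eq:Cacc}, \eqref{eq:gn} and Remark \ref{rem:transport},
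\[
    \Gamma\Span{h,h} = 0, \qquad \Gamma\Span{h}(X \cap [-2,2]^d) \geq 1.
\]
Thus $h$ is conformal and not locally constant. Since $W$ is identified with an open subset of $K$, this contradicts Theorem \ref{thm:rigidity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scalar}]
By the domination principle \cite{LeJan}, the energy measures of $\cE'$ satisfy $C^{-1}\Gamma\Span{f} \leq \Gamma'\Span{f} \leq C\,\Gamma\Span{f}$ for all $f \in \cF$. Take a dense sequence $\{f_i\} \subseteq \cF$ and a finite measure $\nu$ with $\Gamma\Span{f_i} \ll \nu$ for all $i$. Let $M$ and $M'$ be the infinite matrices of the densities of $\Gamma\Span{f_i,f_j}$ and $\Gamma'\Span{f_i,f_j}$. Testing with rational linear combinations shows that $C^{-1}M \leq M' \leq CM$ as quadratic forms, $\nu$-almost everywhere. By Theorem \ref{thm:MainMain}, $M$ has rank at most one. Hence $M' = \kappa M$ for a Borel function $\kappa$ with values in $[C^{-1},C]$. This proves the formula for the functions $f_i$, and by density for all of $\cF$.
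\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:reflected}]
Equip $K$ with its geodesic metric, which is bi-Lipschitz equivalent to the Euclidean one, and let $D \subseteq K$ be an inner uniform domain. Anttila \cite[Section 4]{Anttila} proves that the reflected form on the inner completion of $D$ is a strongly local regular Dirichlet form. He also proves that its energy measures do not charge the boundary, and that inside $D$ they agree with those of $(\cE,\cF)$. Every function in its domain belongs to $\cF_{\loc}(D)$. By Theorem \ref{thm:MainMain}, its index is therefore at most one. The form is non-zero, so the index is one, and Theorem \ref{thm:Hino} completes the proof.
\end{proof}

\end{document}
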